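\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{times}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\jy}{\langle y\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}

\title[Self-similar singularities for the Boltzmann equation]
{Cold beams and self-similar singularities for the Boltzmann equation in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

We study the Boltzmann equation
\begin{equation}\label{eq:B}
\partial_t f+v\cdot\nabla_x f=Q(f,f),\qquad x,v\in\R^2,
\end{equation}
with the collision operator
$$
Q(f,f)(v)=\int_{\R^2}\int_{-\pi}^{\pi}\big(f(v')f(v_*')-f(v)f(v_*)\big)\,
q(|v-v_*|,\theta)\,d\theta\,dv_* .
$$
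If $R_\theta$ is the rotation by $\theta$, the outgoing velocities are
$$
v'=a_\the v+b_\theta v_*,\quad v_*'=v+v_*-v',\qquad
a_\theta=\tfrac12(I+R_\theta),\quad b_\theta=I-a_\theta .
$$
The cross-section $q\ge0$ is even in $\theta$. Averaging $q(r,\theta)$ with $q(r,\theta+\pi)$ does not change $Q$, so we may take it $\pi$-periodic. We write $Q(f,f)=Q^+(f,f)-f\,\nu[f]$, where $\nu[f]$ is the collision frequency.

Fainsilber, Kurlberg and Wennberg~\cite{FKW} approximated $Q$ by sums over lattice points on circles, and proved that the resulting discrete velocity model is consistent for smooth $f$. To pass from consistency to convergence one needs bounds on solutions. They assume the regularity that they need, and they point out that global existence is not understood for the discrete systems. For~\eqref{eq:B} itself there are the global renormalized solutions of DiPerna and Lions~\cite{DL}, to which discrete models can converge~\cite{DM}, but that theory gives no pointwise bounds. Behind all this lies the following question. Suppose that $q$ is smooth and bounded, and that the initial datum is a Schwartz function. Must the solution stay bounded for finite times?

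The answer is no, and the singularity can be of the simplest kind that scaling allows. The function $f=(1-t)^{-1}F(x/(1-t),v)$ solves~\eqref{eq:B} when
\begin{equation}\label{eq:P}
F+(y+v)\cdot\nabla_yF=Q(F,F).
\end{equation}

\begin{thm}\label{th:main}
Let $q_0(r,\theta)$ be a smooth cross-section, bounded above and below by positive constants, and let $\varepsilon>0$. There is a smooth cross-section $q\ge q_0$, equal to $q_0$ for $r\ge\varepsilon$, with the following properties.
\begin{enumerate}
\item Equation~\eqref{eq:P} has a solution $F$ which is analytic in $y$, positive for almost every $v$, and satisfies $\int\sup_y(1+|y|)F(y,v)\,dv<\infty$.
\item Equation~\eqref{eq:B} has a solution $f\ge0$ on $0\le t<1$ which is a Schwartz function of $(x,v)$ for each $t$, and such that
$$
\int\sup_y\big|(1-t)f(t,(1-t)y,v)-F(y,v)\big|\,dv\to0\qquad\text{as }t\to1 .
$$
\end{enumerate}
In particular, $(1-t)\int f(t,0,v)\,dv$ tends to a positive limit.
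\end{thm}

The cross-section is constructed for the purpose, and the theorem says nothing about hard disks. The equation is nevertheless the true Boltzmann equation: it is Galilean invariant, it conserves mass, momentum and energy, and it obeys the $H$-theorem.

The profile consists mainly of finitely many cold beams. In~\eqref{eq:P}, particles with velocity $v$ stream away from the point $y=-v$. A source of strength $1/\epsilon$ in the disk of radius $\epsilon$ about this point therefore sustains a beam of size one in the whole plane. If the particles for this source are taken evenly from $k$ other beams as they cross the disk, each of those loses a fraction $O(1/k)$ in a thin shadow. So many beams can sustain each other, provided that the transfers occur in the right places. We arrange this by chains of fast collisions, which read the position from the ratios of certain densities. The chains run in one direction only, because their by-products are scattered over circles, where they find almost no collision partners.

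Section~\ref{sec:back} collects the tools. In Section~\ref{sec:ideal} we design the chains and solve an idealized problem. The profile is constructed in Section~\ref{sec:profile}, and the proof of Theorem~\ref{th:main} is completed in Section~\ref{sec:proof}. Section~\ref{sec:rem} contains some remarks.

Blow-up from smooth data was recently proved by Jiang, Shao, Wei, Zhang and Zhou~\cite{JSWZZ}, in three dimensions, for the cross-sections $|v-v_*|^\gamma$ with $\sqrt3<\gamma\le2$. This followed the work of Bedrossian et al.~\cite{BCGJVY} on the Landau equation. Those solutions follow an implosion of the Euler equations, and $f$ itself stays bounded. Golding, Henderson and Silvestre~\cite{GHS} showed that the known implosions cannot be used for $\gamma<\sqrt3$, and left open the possibility of a genuinely kinetic mechanism. Theorem~\ref{th:main} provides one, with a bounded cross-section.

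To our knowledge, no backward self-similar solution was known for any cross-section. Such solutions were excluded for soft potentials, under decay assumptions, in~\cite{BGS}, and for the plane Broadwell model by Bressan and Fonte~\cite{BF}, whose similarity variables we use. Blow-up is also known if the loss term is dropped~\cite{ACI}, and non-uniqueness has been announced for data of finite entropy~\cite{OAI}. On the positive side, there are global results for small data in the plane~\cite{CDP} and for large data in one space dimension~\cite{BCP,Zhu}.

Two ideas are borrowed. That of programming a nonlinearity so that it reproduces a state on a smaller scale is due to Tao~\cite{Tao}. That of realizing a prescribed rate law by bimolecular steps, with a supply of fuel and with inert waste, comes from chemical reaction networks, see e.g.~\cite{SSW}.

\section{Analytic background}\label{sec:back}

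\subsection{Transport in similarity variables}

For $0<\kappa\le1/2$, let $\Omega_\kappa=\{y\in\C^2:|\Im y|<\kappa\}$. Put
$$
y^2=y_1^2+y_2^2,\quad \jy=(1+y^2)^{1/2},\quad w(y)=\langle\Re y\rangle,\quad
\omega=(y_1,y_2,1)/\jy .
$$
Let $H_p$ be the space of holomorphic functions on $\Omega_\kappa$ with $\|u\|_p=\sup w^p|u|<\infty$. For a function of $(y,v)$ we set $\|F\|_p=\int\|F(\cdot,v)\|_p\,dv$. Densities are measured in $H_1$, and sources in $H_2$. With $T_v=1+(y+v)\cdot\nabla_y$, the equation $T_vu+\nu u=g$ is solved by
\begin{equation}\label{eq:K}
K_{v,\nu}g(y)=\int_0^1\exp\Big(-\int_\tau^1\nu(y_{\tau'})\frac{d\tau'}{\tau'}\Big)g(y_\tau)\,d\tau,
\qquad y_\tau=-v+\tau(y+v).
\end{equation}

\begin{prop}\label{pr:K}
Let $\nu\in H_1$ and $\Re\nu\ge(\lambda-\frac14)/w$, where $\lambda\ge0$.
\begin{itemize}
\item[(a)] $\|K_{v,\nu}g\|_1\le C\|g\|_2$ for all $v$. For $v$ in a bounded set, the bound improves to $C\|g\|_2/(1+\lambda)$. If $\nu\le\lambda'/w$ and $g\ge w^{-2}$ on $\R^2$, where $\lambda'\ge0$, then $K_{v,\nu}g\ge(1+|v|+\lambda')^{-1}w^{-1}$ there.
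\item[(b)] Let $v,\nu,g$ range over bounded sets. Then $K_{v,\nu}g\in H_1$ is a uniformly continuous function of $(v,\nu,g)$, when $\nu$ and $g$ carry the topology of locally uniform convergence.
\item[(c)] Let $v$, $\rho\in H_1$ and $g\in H_2$ be bounded, with $\Re\rho\ge c/w$. Then $\Lambda\rho K_{v,\Lambda\rho}g-g=O(1/\Lambda)$ on compact subsets of $\Omega_\kappa$, as $\Lambda\to\infty$.
\end{itemize}
\end{prop}

\begin{proof}
Let $z=|\Re y+v|$. At distance $r$ from $-v$ we have $w\ge\langle r-|v|\rangle$. Hence the exponential in~\eqref{eq:K} is at most $C(1+(\tau\langle z\rangle)^{-1/4})$. If $z\le w(y)/2$, then $w(y_\tau)\ge w(y)/2$, and the first bound follows. Otherwise the substitution $r=\tau z$ bounds the integral by
$$
Cz^{-1}\|g\|_2\int_0^\infty(1+r^{-1/4})\langle r-|v|\rangle^{-2}\,dr\le C\|g\|_2/w(y).
$$
The other two bounds follow by comparison with $1/w$, since $|T_vw^{-1}|\le(1+|v|)w^{-2}$ on $\R^2$.

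For (b), the ranges $\tau>1-\epsilon$, $\tau z>1/\epsilon$ and $\tau\langle z\rangle<\epsilon$ make a contribution to the norm which is uniformly small with $\epsilon$. The same holds for the first two ranges in the inner integral. The remaining points $y_\tau$ lie in a compact subset of $\Omega_\kappa$.

For (c), use the identity $K_{v,\nu}g=g/\nu-K_{v,\nu}T_v(g/\nu)$ and Cauchy's estimate on a compact convex set containing $-v$.
\end{proof}

Let $\mathcal P$ be the space of functions $\jy^{-2}p(\omega)$, where $p$ is a polynomial.

\begin{prop}\label{pr:Pi}
There are finite rank operators $\Pi_j:H_2\to\mathcal P$, bounded uniformly on $H_2$, such that $\Pi_jg\to g$ locally uniformly, and uniformly for $\|g\|_2\le1$. The coefficients of $\Pi_jg$ are integrals of $g$ over $\R^2$ against rapidly decreasing functions.
\end{prop}

\begin{proof}
First replace $g$ by $e^{-2\epsilon y^2}g((1-\epsilon)y)=e^{-\epsilon y^2}u(y)$. The function $u$ is holomorphic and rapidly decreasing in a wider strip, so its Fourier transform is $O(e^{-\kappa'|\xi|})$ with $\kappa'>\kappa$. Truncate the Fourier integral and expand $e^{i\xi\cdot y}$ in its Taylor series. This approximates $e^{-\epsilon y^2}u$ in $H_2$, uniformly in $g$, by combinations of finitely many functions $y^\alpha e^{-\epsilon y^2}$.

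Each of these is the limit in $H_2$ of $y^\alpha(1+\epsilon y^2/N)^{-N}$. For large $N$, the latter is a multiple of $y^\alpha t^N(1+ct)^{-N}$, where $t=\omega_3^2$ and $c>0$. Now $y^\alpha t^N\in\mathcal P$. Since $t$ stays in a bounded part of the right half plane, $(1+ct)^{-N}$ is a uniform limit of polynomials in $t$, by Runge's theorem.
\end{proof}

\subsection{Collisions between narrow beams}

A density concentrated near a velocity $d$ will be written $F(y,d+\sigma\xi)=\sigma^{-2}\Phi(y,\xi)$, with $\sigma$ small. We call $\xi$ the {\em label}, and use the norm $\|\Phi\|_p=\int e^{|\xi|}\|\Phi(\cdot,\xi)\|_p\,d\xi$. Let $\mathcal E=L^1(e^{|\xi|}d\xi)$, and let $\gamma$ be the standard Gaussian on $\R^2$.

A {\em step} $u+B\to u'$ is given by two velocities $u,B$ and an angle $\theta\notin\pi\Z$, with $u'=a_\theta u+b_\theta B$. Equivalently, $u-u'$ is orthogonal to $B-u'$. Put $r=|u-B|$, $e=(u-B)/r$ and $e'=R_\theta e$. To first order in $\sigma$, particles with labels $\xi$ and $\zeta$ have relative speed $r+\sigma\varrho$, where $\varrho=e\cdot(\xi-\zeta)$. If they are deflected by $\theta+2\sigma\vartheta/r$, the particle leaving near $u'$ has the label
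\begin{equation}\label{eq:label}
\xi'=a_\theta\xi+b_\theta\zeta+\vartheta\, e'^\perp .
\end{equation}

Each collision will be either {\em accepted}, or else {\em scattered}, which means that its deflection angle is uniformly distributed. In a {\em sharp} step the collision is accepted with $\vartheta=0$. As $a_\theta$ and $b_\theta$ are similarities with $|a_\theta|^2+|b_\theta|^2=1$, two independent labels with law $\gamma$ then give a label with law $\gamma$. In a {\em selective} step it is accepted, with a given $\vartheta$, with density
\begin{equation}\label{eq:acc}
\tfrac12e^{-\beta_1\varrho^2/2}\,(2\pi\beta_2)^{-1/2}e^{-(\vartheta-\beta_3\varrho)^2/2\beta_2},
\qquad \beta_1,\beta_2>0 .
\end{equation}
Since $q$ must be even, half of the accepted collisions have the opposite deflection. A step therefore has four outgoing velocities: $u'$, $u+B-u'$, and their mirror images in the line through $u$ and $B$. Each receives half of the accepted flux. For $\theta=\pi/2$ they coincide in pairs.

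\subsection{Results on fixed points and compactness}

\begin{thm}[Earle and Hamilton~\cite{EH}]\label{th:EH}
Let $\mathcal O$ be a bounded domain in a complex Banach space, and let $\Psi:\mathcal O\to\mathcal O$ be holomorphic, with image at positive distance from the complement of $\mathcal O$. Then $\Psi$ has a unique fixed point, and all orbits converge to it.
\end{thm}

\begin{thm}[see~\cite{HPS}, \S5]\label{th:SM}
Let $F$ be a fixed point of a smooth map of a Banach space, at which the derivative has essential spectral radius less than one. Then there is a $C^1$ manifold of finite codimension through $F$, whose orbits all converge to $F$.
\end{thm}

We need three more facts. The strong integral of a bounded, strongly continuous family of compact operators is compact~\cite{Voigt}. For every $K$, each large enough finite set carries a tournament in which any $K$ elements are all beaten by some one element~\cite{Erdos}. Finally, a polynomial that is positive on $[0,1]^3$ has positive coefficients in the Bernstein basis $\prod_ix_i^{\alpha_i}(1-x_i)^{m-\alpha_i}$, $0\le\alpha_i\le m$, for all large $m$.

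\section{An idealized network of collisions}\label{sec:ideal}

\subsection{Beams and channels}

Let $z_l$, $l\in\Z/6\Z$, be the vertices of the regular hexagon in the unit circle, and let $\iota>0$ be small. The {\em beams} are the following velocities:
\begin{itemize}
\item the {\em fuel} beams $A_{l,1},\dots,A_{l,k}$, within $\iota$ of $z_l$;
\item the {\em sensors} $S_i^\pm$, which for $i=1,2,3$ are within $\iota$ of $z_0$, and for $i=0$ are within $\iota$ of $\pm(1+10\iota)z_0$.
\end{itemize}
The circle $\mathcal C$ with diameter $S_0^+S_0^-$ encloses all other beams. Every other sensor collides with $S_0^+$ at a rate $\mu$. These collisions are scattered, apart from the small fraction used in (1) below.

Let $X$ be a beam near $z_l$, let $1\le j\le k$, and let $\alpha\in\{0,\dots,m\}^3$. The {\em channel} $(X,j,\alpha)$ makes particles of velocity $X$ out of the fuel beams
$$
A=A_{l+2,j},\qquad A'=A_{l+5,j},\qquad A''=A_{l+1,j},\qquad M=A_{l+3,j}.
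$$
It has four stages.
\begin{enumerate}
\item {\em Source.} A small fraction of the collisions between $S_0^+$ and $S_0^-$ is accepted in a sharp step, which gives a velocity $d_0\in\mathcal C$.
\item {\em Reading.} There follow $3m$ sharp steps $d_0\to d_1\to\dots\to d_{3m}$. For each $i=1,2,3$ there are $m$ of them in which the particle collides with $S_i^+$ and $S_i^-$, at the same rate. In $\alpha_i$ of these, collisions with $S_i^+$ are accepted and those with $S_i^-$ are scattered. In the rest it is the other way round.
\item {\em Amplifier.} Next come $n$ levels of sharp steps with the partner $A$ and $\theta=\pi/2$, in which both outgoing particles go on. The last level has four velocities. We keep $u_1=A+a_{\pi/2}^n(d_{3m}-A)$, whose share of the flux tends to $1/4$ as $n\to\infty$.
\item {\em Delivery.} Finally there are two selective steps, $u_1+A'\to u_2$ and $u_2+A''\to X$.
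\end{enumerate}
The intermediate velocities that go on are called {\em carriers}. All other outgoing velocities of accepted collisions, except $X$, are called {\em by-products}. They are removed by scattered collisions with $M$. The colliding pairs listed so far are the {\em designed} pairs.

The positions are determined backwards from $X$. In a step $d+B\to d'$ we have
\begin{equation}\label{eq:back}
d=d'+s\,(B-d')^\perp ,
\end{equation}
with a real parameter $s$. The line~\eqref{eq:back} for the last step is close to the chord from $z_l$ to $z_{l+4}$. It meets the circle with diameter $AA'$ transversally near $z_{l+4}$. Thus the two parameters of the delivery can put $u_1$ anywhere near $A$. Then $u_2$ is near $z_{l+4}$, and both angles are near $2\pi/3$.

We take $u_1$ so close to $A$, and the parameters for $d_{3m-1},\dots,d_1$ so small, that the amplifier and $d_1,\dots,d_{3m}$ lie in a tiny neighbourhood of $A$. Lastly, $d_0$ is a point where its line~\eqref{eq:back} meets $\mathcal C$.

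We choose the selective steps so that the channel delivers the law $\gamma$ when all beams have this law. In the first, let $\beta_3=0$ and $\beta_2=\beta_1/(1+2\beta_1)=\epsilon_0$. By~\eqref{eq:label}, the label of $u_2$ is then Gaussian, with variance $1-\epsilon_0$ in the radial direction and $1+\epsilon_0$ across it. For the exact hexagon, the last step multiplies this label by $\frac12R_{\pi/3}$, while the radial direction turns by $2\pi/3$. Without selection, the new radial and transversal variances would thus be $1+\epsilon_0/8$ and $1-\epsilon_0/8$.

To first order, the parameters of the last step change these two variances and the covariance by $-\beta_1$, $\beta_2$ and $\beta_3$. By the implicit function theorem they can be chosen, with $\beta_1,\beta_2>0$, so that the law is exactly $\gamma$. We fix a small $\epsilon_0$ and then a small $\iota$, both independent of $k$.

\subsection{General position}

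We take the coordinates of the beams, and the free parameters $s$ of all channels, to be algebraically independent over $\Q$. An algebraic relation that holds for these values then holds identically.

\begin{prop}\label{pr:gen}
No by-product is a beam or a carrier. Consider the distances from a beam to another beam, from a beam to a carrier, and from a by-product to its beam $M$.
\begin{itemize}
\item[(a)] Those of the last two kinds are non-constant functions of the parameters of their channel.
\item[(b)] No two of them have ratio $1$ or $2$, unless both are distances from $A$ to carriers in the amplifier of one channel.
\item[(c)] A distance from a by-product to a beam other than its $M$ is not equal to any distance of the third kind.
\end{itemize}
\end{prop}

\begin{proof}
We go backwards through one channel, and let $B',B''$ be beams. If $d$ is given by~\eqref{eq:back} with a free $s$, then $|d-B'|^2$ is quadratic in $s$, while the carriers constructed before do not depend on $s$. If $|d-B'|$ and $|d-B''|$ are proportional, they are equal, and $s=0$ gives $|d'-B'|=|d'-B''|$. By induction, $B'=B''$.

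The carriers of the amplifier are $A+L(u_1-A)$, for various $L\in\Q(i)$ acting by complex multiplication, and $u_1$ ranges over an open set. Two of their distances to beams are proportional only if they vanish for the same $u_1$. Hence the two pairs are the same, or both beams are $A$.

For fixed $d_0$, the point $d_1$ can move, but only on a circle whose centre is not a beam. So the distances of $d_1$ are not proportional to those of $d_0$. Also, $d_0$ moves along $\mathcal C$ with the last free parameter, which moves $d_1$ along a line and leaves the other carriers fixed. The ratio $|d_0-B'|/|d_0-B''|$ is not constant on $\mathcal C$ for $B'\ne B''$. Indeed, the two beams would have to be collinear with the centre of $\mathcal C$ without lying on $\mathcal C$.

The by-products of a step with a free parameter move with it, and differ from $d$. Carriers constructed earlier do not move with this parameter, and later ones move with later parameters. The same argument applies to the by-products of the amplifier. Four cases remain.
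\begin{itemize}
\item The by-products of $u_1\to u_2$ are far from the amplifier.
\item Those of the source lie on $\mathcal C$, where the only carrier is $d_0$.
\item Those of $d_0\to d_1$ move on a circle when $d_0$ is held fixed and the last two parameters vary. Meanwhile $d_2$ moves on a line, and the carriers constructed before it are fixed.
\item The by-products of $d_0\to d_1$ and of the source differ from $d_0$, $d_1$ by the preceding remarks, and because the four outgoing velocities of these steps are distinct.
\end{itemize}
This proves the first assertion, and shows that every by-product moves.

The beam $M$ does not enter the positions in its channel. So if $u$ is a by-product, a distance within this channel can be proportional to $|u-M|$ only if it is $|u-M|$ itself. Statement (a) is now proved, and it excludes all relations between different channels.
\end{proof}

\subsection{A stationary state}

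In the idealized problem, carriers and by-products react at once, and labels obey~\eqref{eq:label}. The unknown is the family $\Phi=(\Phi_B)$ of beam densities. Put
$$
\rho_B=\int\Phi_B\,d\xi,\qquad x_i=\rho_{S_i^+}/(\rho_{S_i^+}+\rho_{S_i^-}).
$$
The flux that reaches $d_{3m}$ is a constant times $\rho_{S_0^+}\rho_{S_0^-}\prod_ix_i^{\alpha_i}(1-x_i)^{m-\alpha_i}$. From there on it is only multiplied by factors that depend on the normalized laws $\Phi_B/\rho_B$. In particular, it does not depend on the size of the fuel densities.

Let $P_X$ be a polynomial that is positive on $[-2,2]^3$, and let $m$ be large. Using the Bernstein basis, we can choose the source fractions so that, when all laws are $\gamma$, the channels $(X,j,\cdot)$ together deliver
$$
k^{-1}\rho_{S_0^+}\rho_{S_0^-}P_X(4x_1-2,4x_2-2,4x_3-2)\,\gamma(\xi).
$$
For fixed $m$, the fluxes in stages (1) and (2) are $O(2^{-n})$. As $n\to\infty$, the amounts of $A,A',A''$ and $M$ used per delivered particle converge to constants. These are bounded by a number $C_0$ that does not depend on $k$ or $m$.

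Let $\Gamma_B(\Phi)(y,\xi)$ be the total production of the beam $B$, and $\Delta_B(\Phi)(y)$ its total consumption. Consumption does not depend on the label. The idealized form of~\eqref{eq:P} is therefore
\begin{equation}\label{eq:ideal}
\Phi=\Psi(\Phi),\qquad \Psi(\Phi)_B=K_{B,\,\Delta_B/\rho_B}\Gamma_B .
\end{equation}

\begin{prop}\label{pr:base}
Let $k>2C_0$. One can choose $\mu$, the polynomials $P_X$ and a width $\kappa_1$ so that, in the limit $n=\infty$, equation~\eqref{eq:ideal} has a solution $\Phi^0_B=\rho_B^0\gamma$. Here $\rho_B^0\in H_1$ is real on $\R^2$, and on $\Omega_{\kappa_1}$ we have $\Re\rho^0_B\ge c/w$ and $\Re(\Delta_B/\rho_B^0)\ge c/w$.
\end{prop}

\begin{proof}
For the sensors take $\rho^0_{S_i^\pm}=(1\pm\omega_i/2)/\jy$, with $\omega_0=0$. Then $4x_i-2=\omega_i$, and $X$ is produced at the rate $\jy^{-2}P_X(\omega)$. For a sensor $S$, a direct computation gives $T_S\rho^0_S\in\mathcal P$. The loss $\Delta_S$ is also in $\mathcal P$, and its polynomial is at least $\mu/2$ on the unit sphere. For large $\mu$, the equation $T_S\rho_S^0+\Delta_S=\jy^{-2}P_S(\omega)$ thus defines a polynomial that is positive on the sphere. Adding a large multiple of $(|\omega|^2-1)^2$ makes it positive on the cube.

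For a fuel beam $A$, the equation is
$$
T_A\rho_A^0=\jy^{-2}\Big(P_A(\omega)-\frac1k\sum_{X\ne A}c_{A,X}P_X(\omega)\Big),
\qquad 0\le c_{A,X}\le C_0 .
$$
Let $\psi\ge0$ be continuous and nonincreasing, with $\psi(0)=1$ and $\psi(1)=0$. For each fuel beam put $g_A(y)=\epsilon^{-1}\psi(|y+A|/\epsilon)$. No three beams are collinear. So for small $\epsilon$ the supports are disjoint, and a line through $-A$ meets at most one of the others.

By~\eqref{eq:K}, $|y+A|K_{A,0}g(y)$ is the integral of $g$ over the segment from $-A$ to $y$. Take $g=g_A-k^{-1}\sum c_{A,X}g_X$, the sum being over fuel beams. For $|y+A|\ge\epsilon$ the integral is at least $(1-2C_0/k)\int_0^1\psi$, and for $|y+A|\le\epsilon$ it is at least $c|y+A|/\epsilon$. Hence $K_{A,0}g\ge c/w$ on $\R^2$.

The function $\jy^2g_A$ extends to a nonnegative continuous function of $\omega$ on the cube. Approximate it uniformly by a positive polynomial. By Proposition~\ref{pr:K}(a) the lower bound persists. Then multiply all these polynomials by one large constant, which absorbs the cost of the sensors. Cauchy's estimate extends the lower bounds from $\R^2$ to a strip.
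\end{proof}

We now fix $k$, also large enough for the tournament in Section~\ref{sec:q}, and we fix the beams, $\mu$ and the $P_X$.

\subsection{Tuning the last steps}

In the last step of each channel $(X,1,\alpha)$, multiply~\eqref{eq:acc} by $1+h_{X,\alpha}(\varrho,\vartheta)$. The functions $h_{X,\alpha}$ will be small, and will lie in a finite dimensional space of smooth functions with bounded derivatives. We regard $h=(h_{X,\alpha})$ as one more unknown.

\begin{prop}\label{pr:lin}
There are $m$ and $n$, a small real $h^0$, and a real linear map $P$ of finite rank, with the following property. If $h=h^0+P(\Phi-\Phi^0)$, then $\Phi^0$ is a fixed point of $\Psi$, and $\mathcal L=D\Psi(\Phi^0)$ has spectral radius less than one on every strip $\Omega_\kappa$ with $\kappa\le\kappa_1$.
\end{prop}

\begin{proof}
{\em The effect of $h$.} Let $\gamma_h$ be the change in the outgoing label density caused by the factor $1+h$. Given $(\varrho,\vartheta)$, the outgoing label is Gaussian, with a fixed covariance and a mean which is an invertible linear function of $(\varrho,\vartheta)$. The translates of a Gaussian span a dense subspace of $\mathcal E$, and so the $\gamma_h$ are dense in $\mathcal E$.

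Combining the channels $(X,1,\cdot)$, we can add to $\Gamma_X$ any term $\jy^{-2}p(\omega)\gamma_h(\xi)$ in which $p$ has degree at most $m$ in each variable. The only side effect is that $M$ must remove three more by-products for each extra particle. Let $\mathsf S$ be the matrix of the map $X\mapsto M$. Its eigenvalues have modulus $0$ or $1$, so $I-3\mathsf S$ is invertible. We can therefore prescribe the net change of $\Gamma_B-\Delta_B\gamma$ freely among sums of such terms, for all $B$ at once.

For finite $n$, the defect of $\Phi^0$ in its equation is of this form, with $\gamma_h$ a multiple of $\gamma$, and it tends to zero as $n\to\infty$. Constants $h^0$ that tend to zero cancel it exactly.

{\em The derivative for fixed $h$.} It has the form $K\mathcal M$. Here $K$ is the operator in~\eqref{eq:ideal} at $\Phi^0$, and $\mathcal Mu$ is the variation of $\Gamma_B$ minus $\Phi_B^0$ times the variation of $\Delta_B/\rho_B$. Thus $\mathcal M$ is a finite sum of products of a multiplier in $H_1$ and an operator on $\mathcal E$.

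These operators are compact. Indeed, each takes a point mass at $\zeta$ to a combination of Gaussians that depends continuously on $\zeta$. Its norm is $o(e^{|\zeta|})$, because $|a_\theta|,|b_\theta|<1$.

Fix $m$ and let $n\to\infty$, with $u_1\to A$. A fuel label that enters $i$ levels before the end of the amplifier is multiplied by a similarity of ratio $2^{-i/2}$. So a perturbation of the normalized law of $A$ contributes $O(2^{-i/2})$ at that level, and the labels of stages (1) and (2) contribute $O(2^{-n/2})$. The turns taken in the last levels become independent and uniform. Hence $\mathcal M$ converges in norm to an operator $\mathcal M_\infty$ of the same form. It involves only the polynomials $P_X$, and not $m$.

{\em The choice of $P$.} On $\Omega_{\kappa_1}$ we have $\|K(I-\Pi_j)\|\to0$, by Propositions~\ref{pr:K}(b) and~\ref{pr:Pi}. Approximate also the compact operators on $\mathcal E$ by operators of finite rank. We obtain a real operator $\mathcal M'$ of finite rank, whose values are sums of terms $\jy^{-2}p(\omega)\gamma_h(\xi)$, such that $\|K(\mathcal M_\infty-\mathcal M')\|\le1/4$. Choose $m$ larger than the degrees that occur, and let $Pu$ be the change of $h$ whose net effect in the limit $n=\infty$ is $-\mathcal M'u$. For large $n$, we then have $\|\mathcal L\|\le1/2$ on $\Omega_{\kappa_1}$.

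{\em Thinner strips.} The map $P$ uses only real values of $y$, so it is bounded on every strip, and $\mathcal L$ is compact there by the same approximation. Suppose that $\mathcal Lu=\lambda u$ on $\Omega_\kappa$, with $|\lambda|\ge1$. Split $K=K'+K''$, where $K''$ is the part of~\eqref{eq:K} with $\tau>1-\epsilon$. Choose $\epsilon$ so that $\|K''\mathcal M\|\le1/2$ on all the strips.

The function $(\mathcal L-K''\mathcal M)u$ extends to the strip of width $\min(\kappa/(1-\epsilon),\kappa_1)$. Inverting $\lambda-K''\mathcal M$ shows that $u$ extends as well. After finitely many repetitions we reach $\Omega_{\kappa_1}$, and so $u=0$.
\end{proof}

The channels are now fixed, and constants may depend on them.

\section{Existence of a self-similar profile}\label{sec:profile}

\subsection{The cross-section}\label{sec:q}

To each distance $r_i$ between designed partners we assign a {\em window} of relative speeds, with a rate $\Lambda_i$. This rate is $\mu$ for two sensors, $\Lambda$ for a carrier, and $\Lambda^{3/2}$ for a by-product. A window is {\em accepting} if some of its collisions are accepted. A window acts on every pair of particles with the right relative speed, and we add further windows to control what this produces.

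Let $V_0$ be the set of beams and carriers, and let $V_1$ consist of $V_0$ and the by-products. For $1\le p\le7$, let $V_{p+1}$ consist of $V_p$ and the outgoing velocities of accepted collisions between any two points of $V_p$ whose distance is that of an accepting window.

In an accepting window, the partners of a point $d\in V_0$ lie on the circle of radius $r_i$ about $d$. We call this an {\em entry circle}. The outgoing particles lie on smaller circles about $d$, of radii $r_i|\cos(\theta/2)|$ and $r_i|\sin(\theta/2)|$, which we call {\em exit circles}. Let $U$ be the finite set of points where an exit circle meets an entry circle different from it.

For each $u\in(V_8\cup U)\setminus V_1$ we add a window at the distance $r(u)=|u-B(u)|$, for a suitable beam $B(u)$. It has the rate $\Lambda^{5/4}$, and all its collisions are scattered.

\begin{prop}\label{pr:extra}
The beams $B(u)$ can be chosen so that no $r(u)$ is a distance from a beam to a point of $V_0$, and so that $r_{i'}\ne r_i/2$ for all windows $i'$ and all windows $i$ outside the amplifiers.
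\end{prop}

\begin{proof}
There is an absolute constant $K$ such that each $u$ is algebraic over the parameters of at most $K$ channels and the coordinates of a set $\Sigma(u)$ of at most $K$ beams. We let $\Sigma(u)$ include the beams that enter these channels. Take a tournament on the beams as in Section~\ref{sec:back}, and let $B=B(u)$ beat all members of $\Sigma(u)$. In particular $B\notin\Sigma(u)$.

Suppose that $r(u)$ has ratio $1$, $2$ or $1/2$ with a distance in Proposition~\ref{pr:gen}. By part (a), this distance belongs to no channel other than those of $u$. It must depend on $B$, so it is $|d-B|$ for a point $d\in V_1$ that is independent of $B$. Varying $B$ gives $u=d$, a contradiction.

Suppose next that $r(u)=2r(u')$. If $B(u)=B(u')$, varying this beam gives a contradiction. Otherwise we must have $B(u)\in\Sigma(u')$ and $B(u')\in\Sigma(u)$, and then each beats the other.
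\end{proof}

Let $\chi(s)=1/\cosh s$, and let $\sigma\ll\delta\ll1$. Define
\begin{equation}\label{eq:q}
q_1(r,\theta)=\sum_i\Lambda_i\,\chi\Big(\frac{r-r_i}{\delta}\Big)
\Big[p_i(r,\theta)+\frac1{2\pi}\Big(1-\int p_i(r,\theta')\,d\theta'\Big)\Big].
\end{equation}
Here $p_i$ is the density of acceptance, made even and $\pi$-periodic in $\theta$. For a sharp step with angle $\theta_i$, it is a smooth bump of width $\sigma^2$ at $\theta_i$. For a selective step it is~\eqref{eq:acc}, including the factor $1+h$, in the variables $\varrho=(r-r_i)/\sigma$ and $\vartheta=r_i(\theta-\theta_i)/2\sigma$.

We cut $p_i$ off smoothly between $|r-r_i|=\sigma^{1/2}/2$ and $|r-r_i|=\sigma^{1/2}$. We also cut $q_1$ off smoothly at a fixed speed beyond all the $r_i$, which changes it by $O(\Lambda^{3/2}e^{-c/\delta})$. For small real $h$, the function $q_1$ is smooth and nonnegative. The full cross-section is $q_1+c_0\tilde q$, where $\tilde q$ is any given bounded cross-section.

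\begin{thm}\label{th:profile}
Let $\Lambda$ be large, and then $\delta$, $\sigma$ and $c_0$ successively small. There is a small real $h$ for which~\eqref{eq:P} has a solution $F\ge0$, holomorphic in a strip, such that
$$
\|F\|_1\le C\Lambda,\qquad \Re\nu[F]\ge-\tfrac14,\qquad \int\inf_{y\in\R^2}wF\,dv>0 .
$$
\end{thm}

The rest of this section proves the theorem. We write $o(1)$ for quantities that become small when the parameters are chosen in this order. A large number $R$ is fixed before $\Lambda$, in Proposition~\ref{pr:stray}.

\subsection{Decomposition of the solution}

We look for a solution of the form
$$
F=\sum_{d\in V_8}F_d+D+E .
$$
Each $F_d$ is concentrated near $d$, with labels $|\xi|\le\sigma^{-1/4}$, and is measured in the norm for labelled functions. For a beam $B$, $F_B$ is the part of $\Phi_B$ in this range. Every component solves $T_vu+\nu[F]u=g$, where $g$ is its share of $Q^+(F,F)$. The shares are as follows.
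\begin{itemize}
\item Consider collisions of $F_d$ with $F_{d'}$ in a window with $r_i=|d-d'|$. The scattered ones go to $D$. The accepted ones go to $F_{d''}$, where $d''$ is the nominal outgoing velocity, provided that $d''\in V_8$ and the label is in the allowed range.
\item Consider collisions, due to $q_1$, of $E$ with $F_d$ for $d\in V_1$. Outgoing particles within $R\sigma$ of a beam are {\em returned} to that beam.
\item Everything else goes to $E$. We call these the {\em stray} particles.
\end{itemize}

Let $m_d$ be $1$ for a beam, $\Lambda^{-1}$ for a carrier and $\Lambda^{-3/2}$ for a by-product. Put $\rho_d=\int F_d\,dv$, and
$$
|D|_*=\sup_v\iint(q_1+c_0\tilde q)(|v-v_*|,\theta)\,\|D(\cdot,v_*)\|_1\,d\theta\,dv_* .
$$
The total rate $\int q_1\,d\theta$ does not depend on $h$, and hence neither does $|D|_*$.

We first choose the strip. Take $\Phi=\Phi^0$, and solve for the carriers and by-products in their natural order, keeping only designed collisions. By Proposition~\ref{pr:K}(a), their norms on $\Omega_{\kappa_1}$ are at most $C_1m_d/2$, and $\rho_d\ge cm_d/w$ on $\R^2$. By Cauchy's estimate, $\Re\rho_d\ge2c_1m_d/w$ on some strip $\Omega_\kappa$. The numbers $C_1$, $c_1$ and $\kappa$ do not depend on $\Lambda,\delta,\sigma$.

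We work on this strip from now on. By Proposition~\ref{pr:lin}, there is an equivalent norm $\|\cdot\|'$ for the beams in which $\|\mathcal L\|'<1$. For a small $\eta>0$, independent of $\Lambda$, let $\mathcal O$ be the convex domain given by
\begin{align*}
&\|\Phi-\Phi^0\|'<\eta,\\
&\|F_d\|_1<C_1m_d,\quad \inf w\Re\rho_d>c_1m_d&&\text{for carriers and by-products},\\
&\|F_d\|_1<\Lambda^{-5/4-p/5}&&\text{for }d\in V_p\setminus V_{p-1},\ 2\le p\le8,\\
&\|D\|_1<\Lambda,\quad|D|_*<\Lambda^{-3},\quad\|E\|_1<\Lambda^{-7/4}.
\end{align*}
Throughout, $h=h^0+P(\Phi-\Phi^0)$. Define
$$
\lambda_{d,i}(v)=m_d\Lambda_i\,\chi\Big(\frac{|v-d|-r_i}{\delta}\Big),\qquad
\lambda(v)=\sum_{d\in V_1}\sum_i\lambda_{d,i}(v).
$$
Since $|\chi'|\le\chi$ and $\sigma^{3/4}\ll\delta$, a label changes $\chi$ only by a factor $1+o(1)$. The components outside $V_1$ contribute $o(1)$ to the collision frequency. So on $\mathcal O$, uniformly in $v$,
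\begin{equation}\label{eq:nu}
\|\nu(\cdot,v)\|_1\le C\lambda(v)+o(1),\qquad \Re\nu\ge(c\lambda(v)-o(1))/w .
\end{equation}
Thus Proposition~\ref{pr:K} applies to every component. Note that $\lambda\le1$ outside a fixed bounded set.

\subsection{Stray particles}

A stray particle may hit a window by accident and then be amplified. We must show that this cannot go on for ever. Given a source $g$, let $Ng$ be the gain from collisions, due to $q_1$, of $K_{v,\nu}g$ with the $F_d$, $d\in V_1$, leaving out the returned particles.

\begin{prop}\label{pr:stray}
If $R$ is large enough, then $\sum_{j\ge0}\|N^j\|\le C$ on $\mathcal O$, with $C$ independent of $\Lambda,\delta,\sigma,c_0$. The operator norms are taken with respect to $\|\cdot\|_2$.
\end{prop}

\begin{proof}
By~\eqref{eq:nu} and Proposition~\ref{pr:K}(a), a unit source at $v$ gives a collision flux with $F_d$ in the window $i$ of norm at most $C\lambda_{d,i}(v)/(1+\lambda(v))$. Consider the Markov chain which chooses $(d,i)$ with probability $\lambda_{d,i}/(1+\lambda)$, and otherwise stops. It draws the label of the partner from the normalized density $\|F_d(\cdot,\xi)\|_1$, performs the collision, and follows one outgoing particle. It stops if that particle is returned. Then $\|N^j\|$ is at most $C^j$ times the supremum, over starting points, of the probability of surviving $j$ steps.

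The constant $C$ does not depend on $R$. It is therefore enough to find a fixed $j$ for which this probability can be made arbitrarily small. Let $J$ be the number of windows.

{\em Scattered collisions.} As $\delta\to0$, collisions occur only at the exact distances $r_i$. By compactness we may look at exact chains. After a scattered collision the particle is uniformly distributed on a circle. It can collide again only if this is the circle of some radius $r_i$ about some $d\in V_1$.

If that next collision is accepted, the particle is uniform on a smaller circle about $d$, and this can happen at most $J$ times in a row. If it is scattered, the particle is uniform on a circle whose centre has no atoms, and then it almost surely stops. So the probability of surviving $J+2$ steps after a scattered collision is $o(1)$. It remains to consider long runs of accepted collisions.

{\em Accepted collisions.} Those with a by-product as partner have probability $O(\Lambda^{-1/2})$, and we discard them. As $\sigma\to0$, the positions in a run approach an exact chain, each point of which lies on an exit circle and on an entry circle. When these two circles coincide, the radius of the window decreases. Hence within $J+1$ steps the exact chain visits $U$.

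At a point of $U\setminus V_0$, and at any by-product, we have $\lambda\ge c\Lambda^{5/4}$. An accepted collision there has probability $O(\Lambda^{-1/4})$. So we may assume that the chain reaches $V_0$. At a carrier, $\lambda\ge c\Lambda$, and so the partner is a beam, except with probability $O(1/\Lambda)$. By Proposition~\ref{pr:gen}, the step is then a designed one. At a beam the step is designed for the same reason.

From now on the chain follows the channels. After a bounded number of steps it is delivered to a beam, and after a bounded number of further steps it is delivered again.

{\em Return.} The two steps that end with the second delivery are both selective. Indeed, the last step is entered at $u_2$ or at $A''$, and only selective steps lead to these velocities. Let $\xi_0,\xi_1,\xi_2$ be the labels of the particle before, between and after the two steps, and let $e_0,e_1$ be their axes.

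By~\eqref{eq:acc} and the exponential moments of the partners, we may assume that $\varrho$, $\vartheta$ and the partners' labels are at most $R^{1/2}$ in both steps. The excluded probability tends to zero as $R\to\infty$. Then
$$
|e_p\cdot\xi_p|\le CR^{1/2}+o(1)|\xi_p|\quad(p=0,1),\qquad
\xi_1=L\xi_0+O(R^{1/2}),
$$
where $L$ is $a_\theta$ or $b_\theta$ of the first of the two steps.

For the exact hexagon, $e_1=\pm R_{2\pi/3}e_0$, and $L$ rotates by $\pi/3$ or by $-\pi/6$. In both cases $L^Te_1$ is transversal to $e_0$, and this persists for small $\iota$. Hence $|\xi_0|\le CR^{1/2}$, and so $|\xi_2|\le CR^{1/2}<R$. The particle is returned, and the chain stops.
\end{proof}

\subsection{The fixed point}

We define a holomorphic map on $\mathcal O$, by updating the components in the following order.
\begin{enumerate}
\item The carriers and by-products are updated along the channels. The designed part of each source is computed from the updated parent.
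\item $D$ and the $F_d$ with $d\notin V_1$ are updated from the old values.
\item $E$ is replaced by $K_{v,\nu}\sum_jN^jg_E$. Here $g_E$ is the part of its source that does not come from collisions, due to $q_1$, between $E$ and $V_1$.
\item The beams are updated. We use the new carriers and by-products both in the source and in $\nu$, and the new $E$ for the returned particles.
\end{enumerate}
A fixed point solves~\eqref{eq:P}. We check that the image lies strictly inside $\mathcal O$.

{\em The small components.} Accepting windows have rate at most $\Lambda$. So accepted collisions within $V_1$ that are not designed have flux $O(\Lambda^{-1/2})$. Those that involve $V_p\setminus V_{p-1}$, where $p\ge2$, have flux $O(\Lambda^{-1/4-p/5})$. Near a point of $V_8\setminus V_1$ we have $\lambda\ge c\Lambda^{5/4}$. The new $F_d$, for $d\in V_p\setminus V_{p-1}$, therefore has norm $O(\Lambda^{-5/4-p/5-1/20})$.

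The source of $D$ is $O(1)$. It is a mixture of uniform measures on circles, with radii $r_i/2+o(1)$. The windows of the amplifiers do not occur here, since for the allowed labels they accept every collision. By Proposition~\ref{pr:extra}, these radii stay away from all the $r_{i'}$. Such a circle has length $O(\delta^{1/4})$ inside any annulus of radius $r_{i'}$ and width $\delta^{1/2}$. Hence the new $D$ satisfies $\|D\|_1\le C$, and $|D|_*$ tends to zero with $\delta$ and $c_0$.

The source $g_E$ has the following parts:
\begin{itemize}
\item accepted collisions that leave $V_8$, of size $O(\Lambda^{-37/20})$;
\item collisions that involve $D$, of size $O(\Lambda^{-2})$;
\item collisions of $E$ with itself or with $V_8\setminus V_1$, of size $O(\Lambda^{-19/10})$;
\item the tails of the windows, the labels beyond $\sigma^{-1/4}$, and $c_0\tilde q$, all of which tend to zero with $\delta,\sigma,c_0$.
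\end{itemize}
By Proposition~\ref{pr:stray}, the new $E$ is $O(\Lambda^{-37/20})$. The returned particles give the beams a source of norm $O(e^R\Lambda^{-37/20})=o(1)$.

{\em Carriers and by-products.} By Propositions~\ref{pr:gen} and~\ref{pr:extra}, the collisions that are not designed contribute $O(\Lambda^{1/2})$ to the frequency of a carrier. They contribute $O(\Lambda^{5/4})$ to that of a by-product, and $o(1)$ to that of a beam. They also contribute $o(1)$ to all the sources. Their effect on the new $F_d$, $d\in V_1$, is thus $o(m_d)$, uniformly on $\mathcal O$.

The designed collisions alone define holomorphic functions $F_d/m_d$ of $\Phi$. They are bounded uniformly on a fixed ball about $\Phi^0$. So the new carriers and by-products are within $(C\eta+o(1))m_d$ of those for $\Phi^0$. For small $\eta$ they lie well inside the required ranges.

{\em The beams.} Let $\tilde\Psi(\Phi)$ be the new beams when only designed collisions are kept. We claim that
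$$
\tilde\Psi(\Phi^0)=\Phi^0+o(1),\qquad \|D\tilde\Psi(\Phi^0)-\mathcal L\|=o(1).
$$
By Proposition~\ref{pr:K}(c), the flux leaving a carrier or a by-product differs from the flux entering it by $o(1)$, locally uniformly in $y$ and uniformly on the ball. Labels obey~\eqref{eq:label} up to $o(1)$, since $\sigma|\xi|^2\le\sigma^{1/2}$. When one of two colliding laws is Gaussian, the resulting error tends to zero in $\mathcal E$, uniformly for the other law in the unit ball of $\mathcal E$. The same is true of the cutoff at $\sigma^{-1/4}$. Only such terms occur in the value and the first derivative at $\Phi^0$.

So the production and the collision frequency of each beam converge, together with their derivatives at $\Phi^0$, to $\Gamma_B$ and $\Delta_B/\rho_B$. The convergence is bounded and locally uniform in $y$. Proposition~\ref{pr:K}(b) turns it into convergence of the new beams in norm, which proves the claim.

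By Cauchy's estimate on the fixed ball, the new beams satisfy
$$
\|\Phi_{\rm new}-\Phi^0\|'\le\|\mathcal L\|'\eta+C\eta^2+o(1).
$$
If $\eta$ was chosen small enough, this is at most a fixed fraction of $\eta$.

Theorem~\ref{th:EH} now gives a fixed point. Start the iteration from $\Phi^0$, with its carriers and by-products and nothing else. At each stage $h$ is real, the cross-section is nonnegative, and all components are nonnegative for real $y$. The same is then true of the limit. The stated bounds on $F$ follow from the definition of $\mathcal O$, from~\eqref{eq:nu}, and from $\rho^0_B\ge c/w$. This proves Theorem~\ref{th:profile}.\qed

\section{Proof of Theorem~\ref{th:main}}\label{sec:proof}

Let $q_1$ vanish for $r\ge R_1$; this radius is fixed by the geometry. Put $\ell=\varepsilon/R_1$, and apply Theorem~\ref{th:profile} with $\tilde q(r,\theta)=q_0(\ell r,\theta)$. The substitution $f\mapsto c_0\ell^{-2}f(t,x/\ell,v/\ell)$ takes solutions for $q_1+c_0\tilde q$ to solutions for
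$$
q(r,\theta)=q_0(r,\theta)+c_0^{-1}q_1(r/\ell,\theta).
$$
So it is enough to work with $q_1+c_0\tilde q$.

{\em Positivity.} Let $\varphi(v)=\inf_{y\in\R^2}wF$. By the lower bound in Proposition~\ref{pr:K}(a), $\varphi$ is positive wherever the gain term of $\varphi$ for a constant cross-section is positive. For each $\theta$, this gain term is the convolution of the images of $\varphi$ under $a_\theta$ and $b_\theta$.

As $a_\theta+b_\theta=I$, it is positive near any density point of $\{\varphi>0\}$. Thus $\varphi>0$ almost everywhere in some disk. The same formula then gives this in the concentric disk of $\sqrt2$ times the radius, and so on. This proves part (1).

{\em A stable manifold.} Write $f=(1-t)^{-1}G(s,x/(1-t),v)$, with $s=-\log(1-t)$. Then
\begin{equation}\label{eq:G}
\partial_sG+T_vG=Q(G,G).
\end{equation}
Let $\mathcal A$ be the space of functions that are holomorphic in $\Omega_{\kappa/2}$, continuous on its closure, and zero at infinity, with the supremum norm. Let $Y=L^1(\R^2_v;\mathcal A)$. Then $F\in Y$, and $Q$ is a bounded bilinear map on $Y$. So the time one map of~\eqref{eq:G} is defined and smooth near $F$.

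Its derivative is $U(1)$, where $U(s)$ is the semigroup of
$$
\partial_sg+T_vg+\nu[F]g=\mathcal K_0g+\mathcal K_1g .
$$
Here $\mathcal K_0$ and $\mathcal K_1$ are the parts of $g\mapsto2Q^+(F,g)-F\nu[g]$ that come from $c_0\tilde q$ and from $q_1$. For small $c_0$ we have $\|\mathcal K_0\|\le1/4$. Since $\Re\nu[F]\ge-1/4$, the semigroup $U_0(s)$ without $\mathcal K_1$ has norm at most $e^{-s/2}$.

We claim that $\mathcal K_1U(s)$ is compact for $s>0$. The backward characteristics contract $\Im y$ by $e^{-s}$. So $U(s)$ maps $Y$ boundedly to functions that are holomorphic in a wider strip. Approximate $F$ by finite sums of products $u(y)\psi(v)$, with $u\in\mathcal A$ and $\psi\in C_c$. For $q_1$, the maps $g\mapsto Q^+(\psi,g)$ and $g\mapsto\psi\,\nu[g]$ are compact on $L^1(\R^2)$. Indeed, the image of a point mass at $v$ depends continuously on $v$, and it vanishes for large $v$. Montel's theorem and the decay of $u$ now prove the claim.

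By Duhamel's formula and~\cite{Voigt}, $U(1)-U_0(1)$ is compact. Theorem~\ref{th:SM}, applied in the subspace of functions that are real for real $y$, gives a manifold $W$ of finite codimension $p$ through $F$. Solutions of~\eqref{eq:G} that start on $W$ converge to $F$ in $Y$.

{\em Schwartz data.} Consider the functions $\varphi(v)\psi(v)u(y)$, where $\psi$ is bounded and $u\in\mathcal A$ has Gaussian decay. Since $\varphi>0$ almost everywhere, they span a dense subspace of $Y$. Each is bounded by a multiple of $F$ for real $y$. Choose real functions $g_1,\dots,g_p$ of this kind that span a complement to the tangent space of $W$. Then $F+\sum t_jg_j\ge0$ for all small $(t_1,\dots,t_p)$.

Cut this family off at large $v$, mollify it in $v$, and multiply it by $e^{-\epsilon y^2}$. The result is an affine family of nonnegative Schwartz functions. As the approximation is refined, it converges in $Y$ to the original family, which meets $W$ transversally at $F$. So it too meets $W$, and we take $f(0)$ to be the point of intersection. The corresponding solution is nonnegative, exists for $t<1$, and has the limit stated in part (2).

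It remains to see that $f(t)$ is a Schwartz function. On $[0,T]$, with $T<1$, the quantity $\int\sup_xf\,dv$ is bounded. By Galilean invariance, derivatives in $x$ and $v$ act on $Q$ by the Leibniz rule. Also $(1+|v'|)^j\le C_j((1+|v|)^j+(1+|v_*|)^j)$. By induction on the order of the derivative, each quantity
$$
\int\sup_x\,(1+|x|+|v|)^j\,|\partial^\alpha_{x,v}f|\,dv
$$
therefore satisfies a linear Gronwall inequality on $[0,T]$, and stays finite. Sobolev embedding in $v$ completes the proof.\qed

\section{Some remarks}\label{sec:rem}

If $f$ solves~\eqref{eq:B}, so does $\lambda f(\lambda t,\lambda x,v)$. Its mass and energy are those of $f$ divided by $\lambda$, and its entropy is $O(\lambda^{-1}\log\lambda)$. Thus, for the cross-section of Theorem~\ref{th:main}, blow-up occurs with arbitrarily small mass, energy and entropy. The mass in the disk $|x|\le1-t$ is of order $1-t$, so no mass concentrates at the singular point.

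For discrete velocity models, the theorem limits what a stability theory can achieve. Suppose that a family of models, such as that of~\cite{FKW}, converges to $f$ on every interval $[0,T]$ with $T<1$. Then its densities cannot be bounded on $[0,1)$ uniformly in the mesh size. A convergence theorem for large data and general smooth cross-sections must therefore either stop at the first singularity or use a weak notion of solution.

Several questions are left open. The data that we construct lie on a manifold of finite codimension, and we do not know whether an open set of data blows up in this way. Nor do we know whether the solution can be continued in more than one way after $t=1$. Finally, the method is two-dimensional. In three dimensions, a given deflection angle spreads the outgoing particles over a circle, so that a collision between two beams no longer produces a beam.

\end{document}
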